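\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{q}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{im}}

\title[Chern classes of rank $2$ bundles on $\CP^n$]{The Chern classes of complex rank $2$ vector bundles on $\CP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, for every $n$, which pairs of integers are the Chern classes of a complex rank $2$ topological bundle on $\CP^n$. Schwarzenberger's integrality condition is sufficient whenever $n\neq5$. For $n=5$ one further congruence is needed.

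The bundles are built one prime at a time from approximate bundles on $\CP^\infty$, whose obstructions we move to arbitrarily high Adams filtration by passing through a chain of Thom spaces. The same method proves the Feder--Gitler conjecture on self-maps of $\HP^n$ at every odd prime, and hence for all odd degrees.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $n\geq2$. A complex topological vector bundle $V$ of rank $2$ on $\CP^n$ is given by a map $\CP^n\to BU(2)$. Its Chern classes have the form $a_1x$ and $a_2x^2$, where $x$ generates $H^2(\CP^n;\Z)$, and we identify them with the integers $a_1,a_2$.

Not every pair occurs. Let $\alpha,\beta$ be the roots of $t^2-a_1t+a_2$. The class of $V$ in $K(\CP^n)=\Z[y]/(y^{n+1})$ is $(1+y)^\alpha+(1+y)^\beta$, so the Chern classes satisfy the \emph{Schwarzenberger condition} \cite{Schw}
\[
S_n:\qquad \binom{\alpha}{r}+\binom{\beta}{r}\in\Z\quad\text{for }2\leq r\leq n.
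\]

\begin{q}\label{q:main}
Which pairs $(a_1,a_2)$ are the Chern classes of a rank $2$ bundle on $\CP^n$? In particular, is $S_n$ sufficient?
\end{q}

The condition is sufficient for $n\leq3$; the bundles on $\CP^3$ were classified by Atiyah and Rees \cite{AR}. Switzer \cite{Switzer} treated $n=4,5,6$, and found that an additional congruence is needed for $n=5$; see also \cite[Chapter I, \S6]{OSS}. In higher dimensions, non-split examples were constructed by Rees \cite{Rees} and Smith \cite{Smith}, but to our knowledge Question~\ref{q:main} was open for every $n\geq7$. This is the range in which Hartshorne's conjecture \cite{Hart} predicts that all \emph{algebraic} rank $2$ bundles split.

Recent progress on bundles over $\CP^n$ concerns ranks close to $n$. Opie \cite{Opie} classified the rank $3$ bundles on $\CP^5$, and showed that Schwarzenberger's condition is sufficient there. Hu \cite{Hu} and Hu--Opie \cite{HO} enumerate bundles of small corank. Rank $2$ is the opposite extreme: the obstructions to existence lie in the groups $\pi_{2r-2}S^3$ for all $r\leq n$, and most of these groups are unknown.

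We answer Question~\ref{q:main} in all dimensions. Call $(n,a_1,a_2)$ \emph{exceptional} if $n=5$, $a_1$ is even, and $a_1^2/4-a_2\equiv5\pmod8$.

\begin{thm}\label{thm:main}
Let $n\geq2$ and $a_1,a_2\in\Z$. A complex rank $2$ topological bundle on $\CP^n$ with Chern classes $a_1,a_2$ exists if and only if $S_n$ holds and $(n,a_1,a_2)$ is not exceptional.
\end{thm}

The answer also has a closed form. Fix a prime $p$. If $\alpha\in\Z_p$, put $N_p=\infty$. Otherwise $\Q_p(\alpha)$ is a quadratic extension of $\Q_p$, with ring of integers $\mathcal O$, and $\Z_p[\alpha]=\Z_p+p^j\mathcal O$ for a unique $j\geq0$. Put
\[
N_p=\begin{cases}(p+1)p^j&\text{if the extension is unramified,}\\ 2p^{j+1}&\text{if it is ramified.}\end{cases}
\]

\begin{thm}\label{thm:explicit}
A bundle as in Theorem~\ref{thm:main} exists if and only if $n<N_p$ for all primes $p$ and $(n,a_1,a_2)$ is not exceptional.
\end{thm}

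\begin{rmk}
Since $N_p>p$, only the primes $p<n$ need to be checked. For example, $(1,18)$ has discriminant $-71$, which is a square in $\Z_2$, $\Z_3$ and $\Z_5$, and is a non-residue modulo $7$. So this pair occurs on $\CP^7$ and not on $\CP^8$.
\end{rmk}

There is a quaternionic version of Question~\ref{q:main}. The degree of a self-map of $\HP^n$ is the integer by which it acts on $H^4$.

\begin{thm}[Feder--Gitler \cite{FG}]
The degree $d$ of a self-map of $\HP^n$ satisfies, for $1\leq m\leq n$,
\[
C_m:\qquad\prod_{i=0}^{m-1}(d-i^2)\equiv0\quad
\begin{cases}\bmod\ (2m)!&\text{if $m$ is even,}\\ \bmod\ (2m)!/2&\text{if $m$ is odd.}\end{cases}
\]
\end{thm}

Feder and Gitler conjectured the converse. It is known for $n\leq5$ \cite{McG,Granja} and for $n=\infty$ \cite{FG,Sull}.

\begin{thm}\label{thm:FG}
Suppose that $d\in\Z$ satisfies $C_1,\dots,C_n$. For every odd prime $p$ there is a map of degree $d$ from $\HP^n$ to the $p$-completion of $\HP^\infty$. If $d$ is odd, then $\HP^n$ has a self-map of degree $d$.
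\end{thm}

We do not settle the Feder--Gitler conjecture for even $d$. Theorem~\ref{thm:FG} reduces that case to the prime $2$.

Our method has features in common with that of \cite{Opie}. There, Chern data are lifted one prime at a time through a tower of principal fibrations, lifts are adjusted on the top cell, and an obstruction that is invisible on a space is recovered on a Thom spectrum over it. We use this top-cell adjustment at the prime $2$. Our tower is infinite, and our Thom spaces lie over the source instead of the classifying space. The strategy is as follows.
\begin{itemize}
\item We filter the Chern class map of $BU(2)$ by Adams filtration. An \emph{$s$-approximation} is a lift of Chern data on $\CP^\infty$ through $s$ stages.
\item By a vanishing line, an $s$-approximation comes from an actual bundle on $\CP^{M-1}$, where $M$ is about $(p-1)s$. The remaining obstructions then live on $\CP^\infty/\CP^{M-1}$, the Thom space of $M$ copies of the line bundle $L=\mathcal O(1)$.
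\item We multiply the Chern roots by $p$. This replaces $L$ by $L^p$, whose Euler class is zero modulo $p$. Removing the $M$ copies of $L^p$ one at a time produces an $(s+M)$-approximation.
\end{itemize}
The last step multiplies $M$ by exactly $p$, which is also how $N_p$ grows.

The combination of the Euler class of $L^p$ with a vanishing line goes back to the work of Stolz \cite{Stolz} and Meyer \cite{Meyer} on equivariant maps to spheres. Granja \cite{Granja} applied the unstable Adams spectral sequence to the Feder--Gitler conjecture. What is new here is the iteration on $\CP^\infty$, with no loss from one step to the next.

\subsection{Paper outline}
Section~\ref{sec:bundles} proves Theorems~\ref{thm:main} and~\ref{thm:explicit}, assuming Claims~\ref{claim:tower} and~\ref{claim:vanish} and a published low-dimensional computation. The two claims are proved in Section~\ref{sec:claims}. Section~\ref{sec:HP} proves Theorem~\ref{thm:FG}.

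\subsection{Conventions}
\begin{itemize}
\item A prime $p$ is fixed unless we say otherwise, and $\nu$ is the $p$-adic valuation. We write $B=\CP^\infty$, and $Y$ for the $p$-completion of $BU(2)$.
\item We put $K=K(\Z_p,2)\times K(\Z_p,4)$, so that the Chern classes give a map $Y\to K$. A pair $(b_1,b_2)\in\Z_p^2$ also denotes the map $(b_1x,b_2x^2)\colon B\to K$. It is \emph{realized} on $\CP^n$ if its restriction lifts to $Y$.
\item $\Ext_{\mathcal U}$ is taken in unstable modules over the Steenrod algebra, and
\[E^{s,k}=\Ext^s_{\mathcal U}(\Sigma^3\F_p,\Sigma^{3+s+k}\F_p).\]
This is the $E_2$-term of the unstable Adams spectral sequence for $\pi_{3+k}S^3$. We call $k$ the stem.
\item An \emph{$\F_p$-space} is a product of spaces $K(A,i)$ with each $A$ an $\F_p$-vector space.
\end{itemize}

\section{Constructing rank $2$ bundles on $\CP^n$}\label{sec:bundles}

\subsection{A tower over the Chern classes}

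\begin{claim}\label{claim:tower}
The map $Y\to K$ factors through a tower of $p$-complete spaces $\cdots\to Z_2\to Z_1\to Z_0=K$ with homotopy limit $Y$. Write $G_s$ for the fiber of $Z_s\to Z_{s-1}$, with $G_0=*$, and $F_s$ for the fiber of $Y\to Z_s$. Then:
\begin{enumerate}
\item $Z_s\to Z_{s-1}$ is a principal fibration classified by a map to an $\F_p$-space, and $F_s$ is $3$-connected.
\item For $i\geq5$ and $s\geq1$, the middle homology of the complex
\[\pi_{i+1}G_{s-1}\to\pi_iG_s\to\pi_{i-1}G_{s+1}\]
associated to the tower is $E^{s,i-4}$.
\item For $i\geq5$, an element of $\pi_iY=\pi_{i-1}S^3\otimes\Z_p$ lifts to $F_s$ if and only if its Adams filtration is greater than $s$.
\end{enumerate}
\end{claim}

\begin{claim}\label{claim:vanish}
If $p$ is odd, then $E^{s,k}=0$ for $0<k<2(p-1)s-2$. If $p=2$ and $a\geq0$, then $E^{s,k}=0$ for $s\geq4a+2$ and $0<k\leq8a+1$.
\end{claim}

At the prime $2$ we also use the following part of the chart of $S^3$. It is read from \cite{CM}, with the names and compositions of \cite{Toda}.

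\begin{thm}[Curtis--Mahowald, Toda]\label{thm:chart}
Let $p=2$.
\begin{enumerate}
\item For $k>0$, the group $E^{s,k}$ vanishes in each of the following ranges: $k=1$, $s\geq2$; \ $k\leq4$, $s\geq4$; \ $k\leq8$, $s\geq5$; \ $k\leq16$, $s\geq9$.
\item $E^{9,17}=\F_2$, and $E^{s,17}=0$ for $s>9$. The nonzero class detects an element $\bar\mu\in\pi_{20}S^3$ with $\bar\mu\eta\neq0$.
\item $E^{9,19}=\F_2$. The nonzero class survives and detects $\xi\eta$, for an element $\xi\in\pi_{21}S^3$ of filtration $8$.
\end{enumerate}
\end{thm}

The fibration $F_s\to F_{s-1}\to G_s$ has a boundary map $\partial\colon\pi_{i+1}G_s\to\pi_iF_s$; for $s=0$ we put $\partial=0$. Let $i\geq5$ and $o\in\pi_iF_s$. The image of $o$ in $\pi_iG_{s+1}$ is a cycle, so it defines a class $[o]\in E^{s+1,i-4}$. If $[o]=0$, then $o-\partial\lambda$ lifts to $F_{s+1}$ for some $\lambda$.

\begin{lem}\label{lem:boundary}
Let $i\geq5$ and $o\in\pi_iF_s$. If $[o]=0$ and $E^{t,i-4}=0$ for all $t>s+1$, then $o\in\im\partial$.
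\end{lem}

\begin{proof}
Put $o_s=o$, and for $t\geq s$ choose inductively a lift $o_{t+1}\in\pi_iF_{t+1}$ of some $o_t-\partial\lambda_t$. The image of $\partial$ dies in $\pi_iF_{t-1}$. Hence the elements $o_t-\partial\lambda_t$ form a compatible sequence. The homotopy limit of the $F_t$ is contractible, so $\lim_t\pi_iF_t=0$ and $o=\partial\lambda_s$.
\end{proof}

\begin{defn}
An \emph{$s$-approximation} of $(b_1,b_2)$ is a lift $g\colon B\to Z_s$ of $(b_1,b_2)$. It is \emph{exact on $\CP^r$} if a lift $f$ of $g|_{\CP^r}$ to $Y$ is given.
\end{defn}

\begin{const}\label{const:action}
Let $g$ be exact on $\CP^{r-1}$, with lift $f$. The obstruction to extending $f$ to a lift of $g|_{\CP^r}$ is an element $o\in\pi_{2r-1}F_s$. Its image in $\pi_{2r-1}Y$ is $f\circ h$, where $h$ is the attaching map of the $2r$-cell.

Since $G_s$ is an $\F_p$-space, any $\lambda\in\pi_{2r}G_s$ extends from the bottom cell to a map $B/\CP^{r-1}\to G_s$. Let this map act on $g$ through the principal action of $G_s$ on $Z_s$. The result is an $s$-approximation of the same pair which agrees with $g$ on $\CP^{r-1}$. Its obstruction is $o\pm\partial\lambda$.
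\end{const}

\begin{prop}\label{prop:exact}
Put $M(s)=(p-1)(s+1)+2$. If $p=2$, assume that $s=0$ or $s\equiv1\pmod4$. If $(b_1,b_2)$ has an $s$-approximation, then it has one that is exact on $\CP^{M(s)-1}$.
\end{prop}

\begin{proof}
Every approximation lifts to $Y$ on $\CP^2$, because $F_s$ is $3$-connected. For $3\leq r<M(s)$ we have $0<2r-5\leq2(p-1)(s+1)-3$. By Claim~\ref{claim:vanish}, $E^{t,2r-5}=0$ for all $t>s$. So by Lemma~\ref{lem:boundary} the obstruction on the $2r$-cell lies in $\im\partial$, and Construction~\ref{const:action} removes it.
\end{proof}

\subsection{Raising the filtration on Thom spaces}

The next result is the main step.

\begin{prop}\label{prop:raise}
Suppose that $(b_1,b_2)$ has an $s$-approximation $g$ that is exact on $\CP^{M-1}$.
\begin{enumerate}
\item The pair $(pb_1,p^2b_2)$ has an $(s+M)$-approximation.
\item If moreover $g|_{\CP^M}$ lifts to $Z_{s+1}$, compatibly with the lift to $Y$ on $\CP^{M-1}$, then $(pb_1,p^2b_2)$ has an $(s+M+1)$-approximation.
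\end{enumerate}
\end{prop}

\begin{proof}
For a bundle $\xi$ over $B$, let $P_i(\xi)$ be the pair consisting of the disk and sphere bundles of $\xi^{\oplus i}$. Thus $P_0(\xi)=(B,\emptyset)$ and $P_{i-1}(\xi)\subset P_i(\xi)$. The sphere bundle of $L^{\oplus i}$ is $S^\infty\times_{S^1}S^{2i-1}$. Hence $P_i(L)\simeq(B,\CP^{i-1})$, compatibly with the inclusions.

Let $\phi\colon B\to B$ classify $L^p$. It is covered by maps $P_i(L^p)\to P_i(L)$, and it pulls $(b_1,b_2)$ back to $(pb_1,p^2b_2)$. By a \emph{$t$-structure} on $P_i(L^p)$ we mean a lift of $(pb_1,p^2b_2)$ to $Z_t$ over the disk bundle, together with a further lift to $Y$ over the sphere bundle. The pullback of $g$ is an $s$-structure on $P_M(L^p)$.

Suppose given a $t$-structure on $P_i(L^p)$ with $i\geq1$. By Claim~\ref{claim:tower}(1), the obstruction to lifting it to a $(t+1)$-structure is a family of classes in $H^*(P_i(L^p);\F_p)$. Under the Thom isomorphisms, the restriction
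\[H^*(P_i(L^p);\F_p)\to H^*(P_{i-1}(L^p);\F_p)\]
is multiplication by the Euler class $px=0$. So there is a $(t+1)$-structure on $P_{i-1}(L^p)$. After $M$ such steps we have an $(s+M)$-structure on $(B,\emptyset)$, which proves (1).

In case (2), the pullback of $g$ lifts to $Z_{s+1}$ over the sphere bundle of $P_{M+1}(L^p)$. The obstruction to extending this lift over the disk bundle vanishes on $P_M(L^p)$, for the same reason. This gives an $(s+1)$-structure on $P_M(L^p)$, and we continue as before.
\end{proof}

The two propositions fit together because
\begin{equation}\label{eq:growth}
M\big(s+M(s)\big)=p\,M(s).
\end{equation}

\begin{thm}\label{thm:padic}
Let $b_1,b_2\in\Z_p$ and $j\geq0$. The pair $(p^jb_1,p^{2j}b_2)$ is realized on $\CP^n$ in each of the following cases:
\begin{enumerate}
\item $n<(p+1)p^j$ and $(p,j,n)\neq(2,1,5)$;
\item $b_1\equiv b_2\equiv0\pmod p$ and $n<2p^{j+1}$.
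\end{enumerate}
\end{thm}

\begin{proof}[Proof, except for case (1) with $p=2$]
Every pair has a $0$-approximation, and $M(0)=p+1$. In case (2) the map $B\to K$ is zero on reduced mod $p$ cohomology. It therefore lifts to $Z_1$, and $M(1)=2p$.

Now apply Propositions~\ref{prop:exact} and~\ref{prop:raise}(1) alternately. By \eqref{eq:growth}, we obtain an $s_j$-approximation of $(p^jb_1,p^{2j}b_2)$ with $M(s_j)=p^jM(s_0)$, and it can be made exact on $\CP^{M(s_j)-1}$. For $p=2$ in case (2) we have $s_j=2^{j+2}-3\equiv1\pmod4$, so Proposition~\ref{prop:exact} applies at every step.
\end{proof}

\subsection{The remaining case at the prime $2$}

Let $p=2$. We prove Theorem~\ref{thm:padic}(1). The first three steps of the induction need separate attention.

We use one observation about Whitehead products. Twice a generator of $\pi_2Y$ comes from the center of $U(2)$, so its Whitehead product with any element of $\pi_*Y$ vanishes. Let $\iota$ generate $\pi_2\CP^r$. If $f\colon\CP^r\to Y$ has even first Chern class, it follows that
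\begin{equation}\label{eq:whitehead}
[f_*\iota,\gamma]=0\quad\text{for all }\gamma\in\pi_*Y.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:padic}(1) for $p=2$]
\emph{The cases $j=0,1$.} The $0$-approximation of $(b_1,b_2)$ is exact on $\CP^2$. So $(2b_1,4b_2)$ has a $3$-approximation. By Theorem~\ref{thm:chart}(1), $E^{t,k}=0$ for $t>3$ and $k=1,3$. As in Proposition~\ref{prop:exact}, this approximation can be made exact on $\CP^4$.

\emph{The case $j=2$.} By Proposition~\ref{prop:raise}(1), the pair $(4b_1,16b_2)$ has an $8$-approximation $g$. By Theorem~\ref{thm:chart}(1) we can make it exact on $\CP^{10}$, with lift $f$. Let $o\in\pi_{21}F_8$ be the next obstruction and $\bar o=f\circ h$ its image in $\pi_{21}Y$.

The attaching map satisfies $h\eta=[h,\iota]$ in $\pi_{22}\CP^{10}$, because $10$ is even \cite{BJS}. So $\bar o\eta=0$ by \eqref{eq:whitehead}. On the other hand $\bar o$ has filtration at least $9$, so it is $0$ or $\bar\mu$. Since $\bar\mu\eta\neq0$, we get $\bar o=0$. The nonzero class of $E^{9,17}$ detects $\bar\mu$, so $[o]=0$. Lemma~\ref{lem:boundary} and Construction~\ref{const:action} now make $g$ exact on $\CP^{11}$. We again call the lift $f$.

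\emph{The case $j\geq3$.} We first arrange that $g$ satisfies the hypothesis of Proposition~\ref{prop:raise}(2) with $s=8$ and $M=12$. Let $o\in\pi_{23}F_8$ be the obstruction on the $24$-cell, and $\bar o$ its image in $\pi_{23}Y$. By Theorem~\ref{thm:chart}(3), the class $[o]\in E^{9,19}$ is zero exactly when $\bar o$ has filtration at least $10$.

Suppose that $[o]\neq0$. Change $f$ on the top cell of $\CP^{11}$ by $\xi\in\pi_{22}Y$. Since $\xi$ lifts to $F_7$, its image in $\pi_{22}Z_8$ comes from some $\lambda\in\pi_{22}G_8$. Change $g$ by $\lambda$ as in Construction~\ref{const:action}. The new $f$ is then a lift of the new $g$.

The composite of the attaching map $S^{23}\to\CP^{11}$ with the pinch map $\CP^{11}\to\CP^{11}\vee S^{22}$ has three components. They are the attaching map itself, the class $\eta\in\pi_{23}S^{22}$ (as $11$ is odd), and a multiple of the Whitehead product of $\iota$ with the inclusion of $S^{22}$. By \eqref{eq:whitehead}, we have changed $\bar o$ by $\xi\eta$. So we may assume that $[o]=0$.

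After one more use of Construction~\ref{const:action}, the obstruction $o$ lifts to $F_9$. Its image in $\pi_{23}G_9$ is then zero, so $g|_{\CP^{12}}$ lifts to $Z_9$ compatibly with $f$.

Proposition~\ref{prop:raise}(2) gives a $21$-approximation of $(8b_1,64b_2)$. Now $21\equiv1\pmod4$ and $M(21)=24$. From here Propositions~\ref{prop:exact} and~\ref{prop:raise}(1) apply alternately, with $s_j=3\cdot2^j-3$ and $M(s_j)=3\cdot2^j$.
\end{proof}

\subsection{The Schwarzenberger condition}

Put $z=L+L^{-1}-2=y^2/(1+y)$. The expansion of $2\cosh(ax)$ in powers of $z=2\cosh x-2$ gives
\begin{equation}\label{eq:P}
(1+y)^a+(1+y)^{-a}=2+\sum_{m\geq1}T_m(a^2)z^m,\qquad
T_m(\Delta)=\frac2{(2m)!}\prod_{i=0}^{m-1}(\Delta-i^2).
\end{equation}

\begin{lem}\label{lem:T}
Let $\Delta\in\Z_p$ be a non-square, and write $\Delta=p^{2i}\Delta_0$ with $p^2\nmid\Delta_0$. Define $m_0$ by the following table. Then $T_{p^im_0}(\Delta)\notin\Z_p$.
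\begin{center}
\begin{tabular}{llll}
$p$&$\Delta_0$&$m_0$&$\Z_p[\sqrt\Delta]$\\ \hline
odd&a unit&$(p+1)/2$&unramified, $j=i$\\
odd&divisible by $p$&$p$&ramified, $j=i$\\
$2$&$2$ or $3\bmod4$&$2$&ramified, $j=i$\\
$2$&$5\bmod8$&$3$&unramified, $j=i+1$
\end{tabular}
\end{center}
\end{lem}

\begin{proof}
In each row, \eqref{eq:P} gives $\nu(T_{m_0}(\Delta_0))=-1$. It remains to see that $T_{pm}(p^2\Delta)$ and $T_m(\Delta)$ have the same valuation. In the product for $T_{pm}(p^2\Delta)$, the factors with index prime to $p$ are units. The others multiply to $p^{2m}\prod_{i<m}(\Delta-i^2)$. Finally $\nu((2pm)!)=2m+\nu((2m)!)$.
\end{proof}

\begin{lem}\label{lem:bound}
If $(a_1,a_2)$ satisfies $S_n$, then $n<N_p$ for every $p$.
\end{lem}

\begin{proof}
We may assume that $\alpha\notin\Z_p$. If $p=2$ and $a_1$ is odd, then $a_2$ is odd and $N_2=3$. In this case
\[\binom\alpha3+\binom\beta3=\frac{a_1^3-3a_1^2+2a_1+6a_2-3a_1a_2}6\]
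has odd numerator, so $n<3$.

Otherwise $a_1/2\in\Z_p$. Put $\Delta=a_1^2/4-a_2$, and multiply $(1+y)^\alpha+(1+y)^\beta$ by $(1+y)^{-a_1/2}\in\Z_p[[y]]$. By $S_n$ and \eqref{eq:P}, we get $T_m(\Delta)\in\Z_p$ whenever $2m\leq n$. So $n<2p^im_0$ by Lemma~\ref{lem:T}. In each row of the table, $2p^im_0=N_p$.
\end{proof}

For completeness we include a proof of the obstruction on $\CP^5$.

\begin{lem}\label{lem:five}
If $(n,a_1,a_2)$ is exceptional, no rank $2$ bundle on $\CP^n$ has Chern classes $a_1,a_2$.
\end{lem}

\begin{proof}
Otherwise, tensoring with a line bundle gives an $SU(2)$-bundle $V$ on $\CP^5$ with $c_2=-\Delta$ and $\Delta\equiv5\pmod8$. The bundle $V$ is quaternionic, and its second exterior power is the trivial real line bundle. So $\lambda^2[V]=1$, where $\lambda^2\colon KSp\to KO$.

By \cite{Fujii}, $KSp(\CP^5)$ is torsion-free, and
\[KO(\CP^6)=\Z[z]/(z^4),\qquad KO(\CP^5)=\Z[z]/(2z^3,z^4).\]
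The numbers $T_1(\Delta)$ and $T_2(\Delta)$ are integers by $S_5$, and the powers of $z$ are quaternionic. Hence $[V]$ is the restriction of $v=2+T_1(\Delta)z+T_2(\Delta)z^2\in KSp(\CP^6)$.

Rationally, $v=w-T_3(\Delta)z^3$, where $w$ is the series \eqref{eq:P} and $\lambda^2w=1$. Using $\psi^2z^3=64z^3$, we find
\[\lambda^2v=\tfrac12(v^2-\psi^2v)=1+30\,T_3(\Delta)z^3=1+\frac{\Delta(\Delta-1)(\Delta-4)}{12}z^3.\]
The last coefficient is odd. So $\lambda^2[V]\neq1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:explicit}]
If a bundle exists, then $S_n$ holds and the triple is not exceptional, by Lemma~\ref{lem:five}. By Lemma~\ref{lem:bound}, it remains to construct a bundle when the triple is not exceptional and $n<N_p$ for all $p$.

Fix $p$. If $\alpha,\beta\in\Z_p$, the sum of two $p$-adic line bundles realizes $(a_1,a_2)$. Otherwise write $\alpha=b+p^j\theta$, with $b\in\Z_p$ and $\mathcal O=\Z_p[\theta]$. In the ramified case, we can subtract an integer from $\theta$ so that it lies in the maximal ideal. Let $b_1$ and $b_2$ be the trace and norm of $\theta$. They are divisible by $p$ in the ramified case.

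Theorem~\ref{thm:padic} realizes $(p^jb_1,p^{2j}b_2)$ on $\CP^n$. Indeed, the excluded case, in which $n=5$, $p=2$, $j=1$ and the extension is unramified, is exactly the exceptional one. Tensoring with the $p$-adic line bundle of degree $b$ realizes $(a_1,a_2)$.

So for each $p$ we have a map from $\CP^n$ to the $p$-completion of $BU(2)$ with Chern classes $a_1,a_2$. Rationally, $BU(2)$ is $K(\Q,2)\times K(\Q,4)$ via its Chern classes. By the arithmetic fracture square \cite{Sull}, these maps come from a map $\CP^n\to BU(2)$ with the same Chern classes.
\end{proof}

\section{The tower and the vanishing lines}\label{sec:claims}

\subsection{Proof of Claim~\ref{claim:tower}}

Let $R$ be the reduced free $\F_p$-module functor. Let $R_sX=\operatorname{Tot}_sR^{\bullet+1}X$ be the Bousfield--Kan tower, with $R_{-1}X=*$. We use the following facts from \cite[Chapters I and II]{BK} and \cite{BK2}. For connected $X$, the map $R_sX\to R_{s-1}X$ is naturally a principal fibration whose fiber is a simplicial $\F_p$-module $\Gamma_sX$. The groups $\pi_*\Gamma_sX$ form the normalized complex of $\pi_*R^{\bullet+1}X$, which is the $E_1$-term $E_1(X)$ of the unstable Adams spectral sequence. Define
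\[Z_s=K\times^h_{R_{s-1}K}R_{s-1}Y.\]
These spaces are $p$-complete. Their homotopy limit is $Y$, since $Y$ and $K$ are $p$-complete.

(1) By naturality, $Z_s$ is the fiber of a map from $Z_{s-1}$ to the fiber of $B\Gamma_{s-1}Y\to B\Gamma_{s-1}K$. The latter fiber is an $\F_p$-space. The map $Y\to K$ has $4$-connected fiber and is a mod $p$ homology isomorphism through degree $5$. By the relative connectivity lemma \cite[Chapter I, \S6]{BK}, the fiber of $Z_s\to K$ is $4$-connected. So $F_s$ is $3$-connected.

(2) The map $Y\to K$ is injective on mod $p$ homology. Hence $RY\to RK$ is split injective up to homotopy, and $E_1(Y)\to E_1(K)$ is injective. This gives a short exact sequence of complexes
\[0\to\pi_{*+1}\Gamma_{\bullet-1}Y\to\pi_{*+1}\Gamma_{\bullet-1}K\to\pi_*G_\bullet\to0.\]
The term $E_2(K)$ is concentrated in homotopy degrees $2$ and $4$. So for $i\geq5$ the homology at $\pi_iG_s$ is the part of $E_2(Y)$ in filtration $s$ and homotopy degree $i$.

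The algebra $H^*(Y;\F_p)$ is polynomial, and the desuspension of its module of indecomposables is $\Sigma\F_p\oplus\Sigma^3\F_p$. By \cite[Theorem 2.5]{Miller},
\[E_2^{s,t}(Y)=\Ext^s_{\mathcal U}(\Sigma\F_p\oplus\Sigma^3\F_p,\Sigma^{t-1}\F_p).\]
The first summand contributes only in homotopy degree $2$. The second is $E^{s,i-4}$, where $i=t-s$.

(3) Suspension, followed by $S^4\to BU(2)$, maps the spectral sequence of $S^3$ isomorphically onto the second summand. So the Adams filtrations on $\pi_{i-1}S^3$ and $\pi_iY$ agree. We must show that $\gamma\in\pi_iY$ vanishes in $\pi_iR_sY$ if and only if it vanishes in $\pi_iZ_s$.

If $\gamma$ vanishes in $\pi_iR_sY$, its image in $\pi_iZ_{s+1}$ comes from $\pi_{i+1}R_sK$. This group maps to zero in $\pi_{i+1}R_{s-1}K$, because $E_2(K)$ vanishes in homotopy degree $i+1$. So $\gamma$ vanishes in $\pi_iZ_s$.

Conversely, a null-homotopy in $Z_s$ shows that the image of $\gamma$ in $\pi_iR_sY$ comes from the kernel of $\pi_i\Gamma_sY\to\pi_i\Gamma_sK$. This kernel is zero. \qed

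\subsection{Proof of Claim~\ref{claim:vanish} for odd $p$}

We compare $S^3$ with the Moore spectrum, following the idea of Mahowald \cite{Mah} and Harper--Miller \cite{HM}. We give a direct argument, since we need the exact intercept in every stem.

Put $q=2p-2$. Define the \emph{slack} of a class in filtration $s$ and stem $k$ to be $k-qs$. A differential lowers slack by $q+1$. We must show that the classes of $S^3$ in positive stems have slack at least $-2$.

Two stable facts are needed. First, the positive stems of the Adams $E_2$-term of the sphere have slack at least $-2$ \cite[Theorem 3.4.5]{Rav}. Second, the Adams $E_2$-term of the mod $p$ Moore spectrum has slack at least $-1$. Indeed, its May $E_1$-term is $E[h_{i,j}]\otimes P[b_{i,j}]\otimes P[a_i:i\geq1]$, and the only generator of negative slack is the exterior generator $h_{1,0}$, of slack $-1$.

We use the lambda algebra $\Lambda$ \cite{six,HM}. It has generators $\lambda_m$ ($m\geq1$) of slack $q(m-1)-1$ and $\mu_m$ ($m\geq0$) of slack $q(m-1)$. The admissible monomials with first index at most $n$ span a subcomplex $\Lambda(2n+1)$. It is closed under left multiplication by $\mu_0$, and its homology is the $E_2$-term of $S^{2n+1}$. The complex $\Lambda(1)$ is spanned by the powers of $\mu_0$. The quotient
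\[W(m)=\Lambda(2m+1)/\Lambda(2m-1)\]
has a subcomplex $\lambda_m\Lambda(2mp-1)$ with quotient $\mu_m\Lambda(2mp+1)$. In $W(m)$, the differential of $\mu_m$ is a unit multiple of $\lambda_m\mu_0$.

We prove two statements by induction on $s$:
\begin{itemize}
\item[$(A_s)$] For $n\geq2$, the positive stems of $H^s\Lambda(2n+1)$ have slack at least $-2$.
\item[$(B_s)$] For $m\geq1$, $H^sW(m)$ has slack at least $q(m-1)-3$.
\end{itemize}
Both hold for $s=0$. In the long exact sequence for $W(m)$, the towers $\lambda_m\mu_0^i$ and $\mu_m\mu_0^i$ cancel, except for $\lambda_m$. Since $mp-1\geq2$, the remaining classes are controlled by $(A_{s-1})$, and $(B_s)$ follows.

For $n\geq2$, the quotient $\Lambda/\Lambda(2n+1)$ is filtered by the $W(m)$ with $m\geq3$. By $(B_{s-1})$, the kernel of $H^s\Lambda(2n+1)\to H^s\Lambda$ has slack at least $(2q-3)-(q+1)\geq0$. With the stable bound, this gives $(A_s)$.

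In positive stems the homology of $\Lambda(3)$ is that of $W(1)$. Consider the subcomplex
\[W'=\lambda_1\Lambda(2p-1)\oplus\mu_1\Lambda(2p-1)\subset W(1).\]
The quotient is $\mu_1W(p)$, whose homology has positive slack. So it suffices to treat $W'$.

Up to a unit, $W'$ is the mapping cone of left multiplication by $\mu_0$ on $\Lambda(2p-1)$, shifted by the bidegree of $\lambda_1$. It embeds in the similarly shifted mapping cone $C$ of $\mu_0$ on $\Lambda$. The complex $C$ computes the $E_2$-term of the Moore spectrum, so its homology has slack at least $-2$.

The quotient $C/W'$ is filtered by shifts of $W(m)$, with $m\geq p$, by the bidegrees of $\lambda_1$ and $\mu_1$. Its homology therefore has slack at least $q(p-1)-4$. Hence the kernel of $H^*W'\to H^*C$ has slack at least $q(p-2)-5\geq-1$. So $H^*W'$ has slack at least $-2$. \qed

\subsection{Proof of Claim~\ref{claim:vanish} for $p=2$}

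We adapt Adams' proof of the stable vanishing line \cite{Adams} to unstable injective resolutions. For background see \cite{Schwartz}.

Let $\Phi(m)$ be the free unstable module on a class $\iota_m$ of degree $m$. It has a basis of elements $Sq^I\iota_m$, with $I$ admissible of excess at most $m$. Let $J(n)$ be the Brown--Gitler module, characterized by $\Hom(A,J(n))=(A^n)^*$. It is the injective hull of $\Sigma^n\F_2$, it is finite with top degree $n$, and $J(n)^m=(\Phi(m)^n)^*$.

Call a finite unstable module \emph{acyclic} if its $Sq^1$-homology vanishes. The operation $Sq^1$ on $J(n)$ is dual to the maps $\Phi(m+1)\to\Phi(m)$ sending $\iota_{m+1}$ to $Sq^1\iota_m$. The admissible basis shows that these form a complex which is exact in degrees at least $2$. So $J(n)$ is acyclic for $n\geq2$.

\begin{lem}\label{lem:acyclic}
Let $a\geq1$ and $r\geq4a+1$. If $A$ is acyclic with top degree at most $r+8a+3$, then $\Ext^r_{\mathcal U}(\Sigma^3\F_2,A)=0$.
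\end{lem}

\begin{proof}
Let $C_e$ be the module with classes in degrees $e-1$ and $e$, joined by $Sq^1$. An acyclic module of top degree $d$ contains a copy of $C_d$, with acyclic quotient. So it is filtered by modules $C_e$ with $e\leq d$.

The group $\Ext^r_{\mathcal U}(\Sigma^n\F_2,C_e)$ is built from the $E_2$-term of $S^n$ in filtration $r$. It is an extension involving the cokernel of $h_0$ in the stem $\kappa=e-n-r$ and the kernel of $h_0$ in the stem $\kappa-1$. For $n=3$, $r\geq5$ and $\kappa\leq8$, both vanish by Theorem~\ref{thm:chart}(1). This proves the case $a=1$.

An acyclic module has no socle in degrees $0$ and $1$. So its injective hull is acyclic, and so are all the cosyzygies $A_i$ in the minimal injective resolution of $A$. We claim that if $A$ has top degree at most $d$, then $A_4$ has top degree at most $\max(d-12,8)$.

Indeed, the socle of $A_4$ in degree $n$ is $\Ext^4_{\mathcal U}(\Sigma^n\F_2,A)$. For $n\geq9$ and $n>d-12$, this involves only stems $\kappa\leq7$ of $S^n$, which are stable. The stable classes of filtration $4$ in these stems are $h_0^4$ and $h_0^3h_3$. Both are divisible by $h_0$, and $h_0^4$ is not annihilated by $h_0$. So the group vanishes, which proves the claim.

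For $a\geq2$, the top degree of $A_4$ is thus at most $(r-4)+8(a-1)+3$. Since $\Ext^r_{\mathcal U}(-,A)=\Ext^{r-4}_{\mathcal U}(-,A_4)$, the lemma follows by induction on $a$.
\end{proof}

Let $\delta\colon J(n)\to J(n-1)$ be dual to the natural map $Sq^1\colon A^{n-1}\to A^n$. For $t\geq2$, let $\bar J(t)$ be the kernel of $\delta$ on $J(t)$.

\begin{lem}\label{lem:Jbar}
The module $\bar J(t)/\Sigma^t\F_2$ is acyclic, with top degree at most $t-2$. Moreover $\Ext^s_{\mathcal U}(\Sigma^3\F_2,\bar J(t))=0$ unless $t-s=3$.
\end{lem}

\begin{proof}
By the admissible basis, the $Sq^1$-homology of $\Phi(m)$ has a basis of classes $Sq^{|u|}u$, where $u$ runs over the basis elements of even degree. So in degree $n$ it is naturally $\Phi(m)^{n/2}$ if $4\mid n$, and zero otherwise. Dually, the complex
\[J(t)\xrightarrow{\delta}J(t-1)\xrightarrow{\delta}\cdots\xrightarrow{\delta}J(1)\to0\]
has cohomology $\bar J(t)$ at $J(t)$. At $J(n)$ with $n<t$, it has cohomology $J(n/2)$ if $4\mid n$, and zero otherwise.

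These modules $J(n/2)$ are injective and acyclic. They receive no nonzero map from $\Sigma^3\F_2$, because $n/2$ is even. Hence $\Ext^*_{\mathcal U}(\Sigma^3\F_2,\bar J(t))$ is computed by applying $\Hom(\Sigma^3\F_2,-)$ to the complex. Only $J(3)$ contributes, which gives the second assertion.

All terms of the complex except $J(1)=\Sigma\F_2$ are acyclic. By the long exact sequences, the $Sq^1$-homology of $\bar J(t)$ is one-dimensional and lies in degree $t$. Finally, $\bar J(t)$ is $\F_2$ in degree $t$ and zero in degree $t-1$. The first assertion follows.
\end{proof}

Now let $s\geq4a+2$ and $0<k\leq8a+1$. The case $a=0$ is contained in Theorem~\ref{thm:chart}(1). For $a\geq1$, put $t=3+s+k$. By Lemma~\ref{lem:Jbar}, the group $E^{s,k}$ is a quotient of
\[\Ext^{s-1}_{\mathcal U}\big(\Sigma^3\F_2,\bar J(t)/\Sigma^t\F_2\big).\]
This vanishes by Lemma~\ref{lem:acyclic}, since $t-2\leq(s-1)+8a+3$. \qed

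\section{Self-maps of quaternionic projective spaces}\label{sec:HP}

\subsection{Proof of Theorem~\ref{thm:FG}}

Let $p$ be odd. Let $u\in H^4(\HP^\infty)$ be the generator that restricts to $x^2$ on $\CP^\infty$. An \emph{$s$-approximation of degree $d$} is a lift of $(0,-du)\colon\HP^\infty\to K$ to $Z_s$. A further lift to $Y$ on $\HP^n$ has $c_1=0$, so it gives a map of degree $d$ to the $p$-completion of $BSU(2)=\HP^\infty$.

The number $M(s)$ is even. The proof of Proposition~\ref{prop:exact} shows that an $s$-approximation can be made exact on $\HP^{M(s)/2-1}$.

Let $N\subset S^3$ be the normalizer of the maximal torus $T$. The map $BN\to\HP^\infty$ has fiber $\mathbb{RP}^2$, so it is a mod $p$ homology equivalence. The group $N$ has an endomorphism $\phi$ which is the $p$-th power on $T$ and fixes the quaternion $\mathbf j$. It multiplies $H^4(BN;\Z_p)$ by $p^2$.

\begin{prop}\label{prop:raiseH}
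If there is an $s$-approximation of degree $d$ that is exact on $\HP^{m-1}$, then there is an $(s+2m)$-approximation of degree $p^2d$.
\end{prop}

\begin{proof}
Let $\rho$ be the real plane bundle on $BN$ given by $N/\{\pm1\}=O(2)$. Let $\mathbb H$ be the standard representation of $N$. Squaring the two complex coordinates gives a proper $N$-map $\mathbb H\to\rho\oplus\rho$ of degree $4$. With $P_i$ as in the proof of Proposition~\ref{prop:raise}, now over $BN$, we get maps of pairs
\[(\HP^\infty,\HP^{m-1})\longleftarrow P_m(\mathbb H)\longrightarrow P_{2m}(\rho).\]
Both are mod $p$ homology equivalences on each member of the pair. Since $K$, $Z_s$ and $Y$ are $p$-complete, the given approximation transfers to an $s$-structure on $P_{2m}(\rho)$. We pull it back to $P_{2m}(\phi^*\rho)$.

The Euler class of $\phi^*\rho$ lies in mod $p$ cohomology twisted by the orientation character. This cohomology injects into $H^*(BT;\F_p)$, where the class becomes $\pm2px=0$. So each inclusion $P_{i-1}(\phi^*\rho)\subset P_i(\phi^*\rho)$ is zero on mod $p$ cohomology. As in Proposition~\ref{prop:raise}, we obtain an $(s+2m)$-structure on $(BN,\emptyset)$, and we transfer it back to $\HP^\infty$.
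\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FG}]
By Sullivan \cite{Sull}, at any prime the square of a $p$-adic unit is the degree of a self-map of the $p$-completion of $\HP^\infty$. For odd $p$, composing with powers of $\phi$ realizes every nonzero square in $\Z_p$. The constant map has degree $0$.

So let $p$ be odd and let $d=p^{2i}d_0$ be a non-square in $\Z_p$, with $p^2\nmid d_0$. The conditions $C_1,\dots,C_n$ imply that $T_m(d)\in\Z_p$ for $m\leq n$. By Lemma~\ref{lem:T}, $n<p^im_0$.

There is an $s_0$-approximation of degree $d_0$, where $s_0=0$ if $d_0$ is a unit and $s_0=1$ otherwise. In both cases $M(s_0)=2m_0$. By Proposition~\ref{prop:raiseH} and \eqref{eq:growth}, there is an $s_i$-approximation of degree $d$ with $M(s_i)=2p^im_0$. It can be made exact on $\HP^{p^im_0-1}$, which contains $\HP^n$. This proves the first assertion.

Now let $d$ be odd. The case $n=1$ is trivial. For $n\geq2$, the condition $C_2$ gives $d\equiv1\pmod8$, so $d$ is the square of a $2$-adic unit. Thus $d$ is realized at every prime. The fracture square gives a map $\HP^n\to\HP^\infty$ of degree $d$, and cellular approximation compresses it into $\HP^n$.
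\end{proof}

\subsection{The prime $2$}

The proof above does not apply at $p=2$. The squaring map of $T$ does not extend to an endomorphism of $N$, and $BN\to\HP^\infty$ is not a mod $2$ equivalence. For $n\geq2$ and even $d$, the condition $C_2$ forces $8\mid d$. So what remains of the Feder--Gitler conjecture is the following.

\begin{q}
Let $d$ be divisible by $8$ and satisfy $C_1,\dots,C_n$. Is there a map of degree $d$ from $\HP^n$ to the $2$-completion of $\HP^\infty$?
\end{q}

\end{document}
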